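# Fully Dynamic Max-Flow: A $(1+\varepsilon)$-Approximation in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In an undirected graph that does not change, all max-flow values can be computed in almost-linear time. If edges are both inserted and deleted, much less is known, even for one pair of vertices: the fast algorithms for general graphs lose at least a logarithmic factor in the answer. We show that this loss is unnecessary. For all constants $\varepsilon,\delta>0$, we maintain a $(1+\varepsilon)$-approximation of the $(s,t)$ max-flow value of an unweighted graph in $O(m^\delta)$ amortized time per update. The same data structure approximates the connectivity $\lambda$ of any queried pair in $O((\lambda+1)m^\delta)$ time. It is randomized and works against an oblivious adversary.

The main ingredient is a structure theorem. Every graph can be split at random into blocks that meet the rest of the graph in a constant number of vertices, while each cut grows by only a $1+\varepsilon$ factor in expectation.

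## 1 Introduction

For vertices $s,t$ of an undirected graph, let $\lambda(s,t)$ be the value of a maximum flow between them, or equivalently the size of a smallest cut separating them. Gomory and Hu [GH61] showed that one tree encodes all these values. Abboud, Krauthgamer, Li, Panigrahi, Saranurak and Trabelsi [AKL+22] computed this tree in nearly quadratic time, and in almost-linear time for unweighted graphs. The almost-linear bound was later extended to weighted graphs [ALPS23]. This leaves the question of how quickly these values can be kept up to date as the graph changes.

**Definition 1.1 (Fully Dynamic Max-Flow).** Given an undirected unweighted multigraph with vertices $s,t$, maintain an estimate of $\lambda(s,t)$ under edge insertions and deletions.

Throughout, $n$ is the number of vertices and $m$ is an upper bound on the number of edges present at any time.

Exact answers require polynomial update time under a standard conjecture, so the natural target is a $(1+\varepsilon)$-approximation. This has been achieved when there are only insertions [BCK+24a, CKL+24] or only deletions [BCK+24b]. With both kinds of update, we know of no algorithm for general sparse graphs that has a constant approximation ratio and update time $m^{1-\Omega(1)}$. We obtain ratio $1+\varepsilon$ with an arbitrarily small exponent.

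**Theorem 1.2.** For all constants $\varepsilon,\delta>0$, there is a Monte Carlo algorithm that maintains a $(1+\varepsilon)$-approximation of $\lambda(s,t)$ with $O(m^{1+\delta})$ preprocessing time and $O(m^\delta)$ amortized update time.

The pair need not be known in advance.

**Theorem 1.3.** With the same preprocessing and update times, one can answer queries for arbitrary pairs $s,t$. A query returns a $(1+\varepsilon)$-approximation of $\lambda(s,t)$ in $O((\lambda(s,t)+1)\,m^\delta)$ time.

**Remarks.**

1. Each answer is correct with high probability, provided that the updates are fixed in advance. Only the value is reported.
2. The hidden constants are computable but enormous, a tower of several exponentials. Letting $\delta$ tend to zero slowly gives update time $m^{o(1)}$.
3. An edge of integer capacity $w$ counts as $w$ parallel edges, both in $m$ and in the number of updates.

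### 1.1 Related Work

**Algorithms.** Table 1 lists the closest results. Several of them give guarantees that ours does not, such as determinism, general capacities, or fast queries for every pair. Approximate all-pairs max-flow under one kind of update is studied in [GKP+26].

| Updates | Approximation | Update time | Reference |
|---|---|---|---|
| Both | $\mathrm{polylog}(n)$ | $\tilde O(n^{2/3})$ | [CGH+20] |
| Both | $n^{o(1)}$ | $n^{o(1)}$ | [GRST21] |
| Both | exact if $\lambda\le(\log n)^{o(1)}$ | $n^{o(1)}$ | [JS21] |
| Insertions | $1+\varepsilon$ | $m^{o(1)}$ | [BCK+24a, CKL+24] |
| Deletions | $1+\varepsilon$ | $m^{o(1)}$ | [BCK+24b] |
| Both | $\mathrm{polylog}(n)$ | $O(n^\delta)$ | [GHK+26] |
| **Both** | $1+\varepsilon$ | $O(m^\delta)$ | **Theorem 1.2** |

*Table 1: Dynamic max-flow in general undirected graphs, for constant $\varepsilon$ and $\delta$.*

**Hardness Results.** Dynamic $(s,t)$-reachability requires polynomial update time under the OMv conjecture [HKNS15], and it reduces to exact undirected max-flow [Mad11]. Recent lower bounds for partially dynamic max-flow appear in [SW26].

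**Vertex Sparsifiers.** Most fully dynamic algorithms above repeatedly replace the graph by a smaller one that preserves the cuts between certain terminals. This requires sparsifiers of nearly linear size. For terminals of total degree $k$, size $O(k^3)$ is known, both exactly [KW20] and for constant quality [Chu12]. Near-linear size with quality $1+\varepsilon$ is a well-known open question [Liu23]. We get around it by preserving each cut with good probability, which is all that a query needs.

### 1.2 Overview of Techniques

**Notation.** Graphs are undirected multigraphs with unit capacities. We view a cut as a *coloring* of the vertices by 0 and 1. Its *cost* is the number of edges whose ends differ in color.

Fix an integer $L\ge3$, round $m$ up to $p^L$ for an integer $p$, and put
$$q=p^2,\qquad K=8L^2,\qquad \Gamma=p^{1/(2L)}.$$
We assume that $m$ is large. Constants may depend on $\varepsilon$ and $L$, but the exponent in $q^{O(1)}$ is absolute. Isolated vertices are not stored, so all graphs have $O(m)$ vertices. Static max-flows are computed in almost-linear time by [CKL+22].

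**Reduction to a Few Batches.** It suffices to shrink the graph by a factor of about $q$ and to keep the result valid for a constant number of batches of updates. Call a vertex *new* if it first appears in a batch.

**Definition 1.4 (Batch Sparsifier).** A *batch sparsifier with accuracy $\alpha$* receives a graph $G$ and then at most $L$ batches of updates, during which $G$ has at most $2m$ edges. It maintains a graph $H$, and it may abort. It must satisfy the following.

- **(S1)** Preprocessing takes $(|E(G)|+1)\,q^{O(1)}$ time and gives $|E(H)|\le\Gamma(|E(G)|/q+1)$.
- **(S2)** A batch of $x$ updates takes $x\,q^{O(1)}$ time and causes at most $\Gamma x$ updates to $H$.
- **(S3)** New vertices of $G$ are new vertices of $H$. Unless the algorithm has aborted, $\lambda_H(a,b)\ge\lambda_G(a,b)/(1+\alpha)$ for all new $a,b$.
- **(S4)** Fix the input and new vertices $a,b$ in advance. With probability at least $1-\alpha$, there is no abort and the final graphs satisfy $\lambda_H(a,b)\le(1+\alpha)\lambda_G(a,b)$.

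**Lemma 1.5 (Reduction to a Few Batches).** If batch sparsifiers exist for every constant $\alpha>0$, then Theorem 1.3 holds with $q^{O(1)}$ in place of $m^\delta$.

The proof, in Appendix A, follows the batching method of [NSW17, JS21].

**Portal Decompositions.** A region that meets the rest of the graph in only $k$ vertices can be replaced exactly by a graph on $2^{2^k}+k$ vertices [HKNR98]. Large regions usually have large boundaries. We therefore merge the boundary of each region into a few vertices.

**Definition 1.6 (Portal Decomposition).** Let $P$ be a graph and $T$ a multiset of its vertices. Partition $V(P)$ into *blocks*. The *ports* of a block $B$ are the elements of $T$ in $B$, together with the ends in $B$ of edges leading to other blocks. Partition these ports into *groups*, and create a *hub* vertex for each group.

Let $B^\circ$ consist of $P[B]$ and one edge from each port to its hub. For a coloring $\sigma$ of the hubs, let $F_B(\sigma)$ be the least cost of a coloring of $B^\circ$ that extends $\sigma$.

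This is a *$(k,\theta)$-decomposition* if every block $B$ has at most $k$ groups, and $F_B(\sigma)\ge\theta b$ for every nonconstant $\sigma$, where $b$ is the number of ports of $B$.

Merging ports can make cuts larger, and we must control by how much. We first solve a metric version of the problem, in which a port pays for the distance it is moved.

**Theorem 1.7 (Portals for a Given Metric).** For every constant $\varepsilon_1>0$ there are constants $k,\theta>0$ with the following property. Let $P$ have polynomially bounded positive edge lengths $\ell$ of total $\|\ell\|$, and let $|T|\le N$ with $N\ge1$. In $(|E(P)|+N)\,m^{o(1)}$ time we can find, with high probability, a $(k,\theta)$-decomposition with $O(Nm^{3/K})$ ports and a *center* in $V(P)$ for each group, such that
$$\sum_{\text{ports }u}\operatorname{dist}(u,\text{center of the group of }u)\le\varepsilon_1\|\ell\|.$$

Portals of this kind are familiar from approximation schemes for Euclidean and doubling metrics [Aro98, Tal04]. Our metric is arbitrary, but we may choose the scale from a range of width $m^{1/K}$. Since a ball cannot grow beyond $O(m)$ vertices, most scales in this range behave, near any given vertex, as if the dimension were constant. The proof is in Section 4.

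**From Lengths to Cuts.** Räcke [Räc08] showed how multiplicative weights turn a bound for every metric into a bound for every edge. We implement this idea with a dynamic distance oracle, much as [AKL+22] use dynamic shortest paths to pack Steiner trees.

**Theorem 1.8 (Constructing Random Portals).** For every constant $\varepsilon_0>0$ there are constants $k,\theta>0$ with the following property. Given $P,T,N$ with $N\ge1$, $|T|\le N$ and $|E(P)|\le qN$, in $Nq^{O(1)}$ time we can compute, with high probability, a random $(k,\theta)$-decomposition with $O(Nm^{3/K})$ ports.

At most $N/q$ ports are declared *unrouted*. Every other port is given $d=\Theta(\log m)$ paths in $P$, each leading to a port of its own group. Let $\operatorname{load}(e)$ be the number of paths through $e$, divided by $d$. Then:

- **(a)** $\mathbb E[\operatorname{load}(e)]\le\varepsilon_0$ for every edge $e$.
- **(b)** Fix a coloring of $V(P)$ in advance. With high probability, every routed port has at least $d/3$ paths that end in the majority color of its group, with ties going to 0.

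The proof is in Section 3. By (b), a port that disagrees with its group sends many paths across the cut. By (a), there are few such ports.

**Updating the Blocks.** When a few updates hit a block, we do not recompute its replacement. If a cut separates the hubs, it already costs $\theta b$, and the updates are negligible. If it does not, only the vicinity of the updates matters. We remove that vicinity using a local flow and decompose it afresh. Section 2 proves the following.

**Theorem 1.9 (Batch Sparsifiers from Portals).** Batch sparsifiers exist for every constant $\alpha>0$.

**Putting it all together: Proof of Theorems 1.2 and 1.3.** Lemma 1.5 and Theorem 1.9 give Theorem 1.3, because $q^{O(1)}=m^{O(1/L)}$ and $L$ is an arbitrarily large constant.

For Theorem 1.2, query the pair $s,t$, and keep the answer $\tilde\lambda$ for the next $\lfloor\varepsilon\tilde\lambda\rfloor$ updates. Query again at the update after those. An update changes $\lambda(s,t)$ by at most one, so the answer remains a $(1+O(\varepsilon))$-approximation. The next query takes $O((\tilde\lambda+1)m^\delta)$ time, which we charge to these $\lfloor\varepsilon\tilde\lambda\rfloor+1$ updates. Rescaling $\varepsilon$ finishes the proof. ∎

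## 2 Batch Sparsifiers Given Portal Decompositions

This section proves Theorem 1.9. Let $\varepsilon_0$ be a sufficiently small constant in terms of $\alpha$ and $L$, and take $k,\theta$ from Theorem 1.8. The algorithm works in *steps*. We will see that there are at most $Z=(L+1)^2$ steps in total.

**Creating Blocks.** The procedure $\mathrm{Create}(U)$ turns a vertex set $U$ into blocks.

1. Each component of $G[U]$ that has fewer than $q$ edges and no edge leaving $U$ becomes a block without ports. Let $P$ be the rest of $G[U]$, and put into $T$ the end in $U$ of every edge leaving $U$.
2. Partition the edges of $P$ into connected *pieces*. A component with fewer than $q$ edges is one piece, and it already contains an element of $T$. Divide every other component into pieces with between $q$ and $3q$ edges, by the usual bottom-up scan of a spanning tree [Fre85]. For each of these pieces, add one of its vertices to $T$ as a *dummy port*.
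3. Apply Theorem 1.8 with $N=\lceil |T|+|E(P)|/q\rceil$.
4. For each block $B$ and each coloring $\sigma$ of its hubs, compute an optimal extension to $B^\circ$. Merge the vertices of $B$ that receive the same color in all these extensions. Delete loops, and reduce every bundle of parallel edges to at most $b$ edges. The result is the *gadget* of $B$.

The gadget has $O(b)$ edges. It has the same function $F_B$ as $B^\circ$: merging preserves each chosen extension, and capping the bundles is harmless because $F_B\le b$.

For $v\in B$, define once and for all
$$\mu(v)=\operatorname{ports}(v)+\deg_{P[B]}(v)/q .$$
For $Y\subseteq B$, let $\partial^\circ(Y)$ count the edges of $P[B]$ that leave $Y$.

Consider a piece with an edge incident to $Y$. If it lies inside $Y$, it contains its own port of $Y$. Otherwise it has an edge with exactly one end in $Y$, and this edge is either counted by $\partial^\circ(Y)$ or gives a port of $Y$. Each piece contributes at most $6q$ to the total degree of $Y$. Hence
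$$\mu(Y)\le7\big(\partial^\circ(Y)+\operatorname{ports}(Y)\big).\tag{1}$$
For the portless blocks of item 1, the same definition gives $\mu(B)<2$.

**The Maintained Graph.** A block loses vertices over time, and those that remain form its *core*. Vertices in no core are *free*. New vertices always stay free.

An edge is *inner* if it joined two vertices of a block when the block was created, it has not been deleted, and both its ends are still in the core. All other edges of $G$ are *outer*.

The original ports of a block start out *attached*. A port ceases to be attached when its edge is deleted, when its vertex leaves the core, or when the algorithm *detaches* it. An end of an outer edge at a core vertex is *loose* if it is not an attached port.

A core vertex receives a *scar* whenever it loses an inner edge, loses an attached port, or gains an inserted edge. Scars are permanent. Every loose end has its own scar.

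Define $G^*$ by replacing every outer edge $uv$ with a path $u,u',v',v$. Here $u'$ is:

- the hub of the port, if the end at $u$ is attached;
- a private vertex, if that end is loose;
- $u$ itself, if $u$ is free.

The vertex $v'$ is defined in the same way. Also join every attached dummy port to its hub. Thus $G^*$ consists of the middle edges $u'v'$ and, for each block, a graph $B^*$ on its core, its hubs and its private vertices.

The sparsifier $H$ is obtained from $G^*$ by replacing each $B^*$ with the *original* gadget of $B$, plus an edge from each private vertex to the first hub of $B$.

**Trimming.** Write $\operatorname{sc}(v)$ for the number of scars at $v$. A block has *slack $\xi$* if there are a flow $f$ on its inner edges, with $|f|\le1+\xi$, and absorbed amounts $0\le a(v)\le\xi\mu(v)$, such that
$$\operatorname{sc}(v)\le\operatorname{out}_f(v)+a(v)\quad\text{for all core vertices }v.\tag{2}$$
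Here $\operatorname{out}_f$ is the net outflow. A newly created block has slack 0.

The next lemma restores (2) after new scars appear. It adapts the local flows of [OZ14] and the trimming of [SW19]. We take $1/\eta$ to be a sufficiently large integer of order $\log m$, so that the slack never exceeds $\varepsilon_0/30$ during $Z$ applications.

**Lemma 2.1.** Suppose that a block receives $y$ new scars. In $y\,q^{O(1)}$ time we can remove a set $S$ from its core and restore (2), increasing the slack by $O(\eta\log m)$. Each of the following is $O(y/\eta)$: $\mu(S)$, the number of scars on $S$, and the number of further scars created.

*Proof.* The *excess* at $v$ is the amount by which (2) fails. Each new scar creates excess at most 3, including the effect of discarding the flow on a lost edge. We work in rounds. Let $x>0$ be the total excess at the start of a round.

Increase $\xi$ by $\eta$. Every inner edge now has residual capacity at least $\eta$ in both directions, and every vertex can absorb at least $\eta\mu(v)$ more. Run $h+1$ phases of Dinic's algorithm, where $h=8q/\eta$, sending excess to vertices that can absorb it.

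Call $v$ *full* if $a(v)=\xi\mu(v)$. The full vertices have total $\mu$ at most $x/\eta$, and hence total inner degree at most $qx/\eta$. Each phase scans the edges of full vertices only. The round therefore takes $x\,q^{O(1)}$ time.

If excess remains, let $V_j$ be the set of vertices at residual distance $j$ from the vertices with excess. All vertices of $V_0,\dots,V_h$ are full. For some $j<h$, at most $qx/(\eta h)=x/8$ edges join $V_j$ to $V_{j+1}$. Remove $S'=V_0\cup\dots\cup V_j$ from the core.

Apart from those $x/8$ edges, every inner edge leaving $S'$ is saturated outward. A saturated edge brought at least one unit into its remaining endpoint, which covers the new scar there. Each other edge creates excess at most 3. All the old excess lay in $S'$, so the total excess is now at most $x/2$.

During the round, the net flow out of $S'$ rose by at most $x$. It rose by at least $\eta$ on each saturated edge, and fell by at most 4 on each of the others. Thus at most $2x/\eta$ edges leave $S'$. We also have $\mu(S')\le x/\eta$. Summing (2) over $S'$, and allowing for the excess, gives $\operatorname{sc}(S')=O(x/\eta)$.

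All quantities are multiples of $\eta/q$, so there are $O(\log m)$ rounds. The values of $x$ sum to $O(y)$, and the bounds follow. ∎

The *damage* of a block is the number of scars it has ever received, plus the total $\mu$ of the vertices removed from it. An application of Lemma 2.1 accounts for $O(y/\eta)$ damage. We may therefore fix a constant $c>0$ such that $Z$ applications, each with $y\le c\eta b$, leave the damage at most
$$\varepsilon_0\theta b/4.\tag{3}$$

**The Algorithm.** Preprocessing executes item 3 below with $U=V(G)$. A batch of $x$ updates starts at item 1.

1. Add up the loads of the edges deleted in this batch, over all earlier calls to Create. Abort if the sum exceeds $x$. Otherwise, detach every attached port that has at least $d/(6L)$ paths through these edges. Apply the batch to $G$ and record all the new scars.
2. Consider each block with $y\ge1$ unprocessed scars. If $y>c\eta b$, *dissolve* the block, releasing its whole core. Otherwise, apply Lemma 2.1 and release $S$.
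3. Call Create on the set $U$ of released vertices. Detach the unrouted ports. If there were any, return to item 2.

Each execution of item 3 ends one step.

### 2.1 Correctness

**Lemma 2.2.** Fix a block and a coloring of its hubs and private vertices. The least cost of extending this coloring in $B^*$, and the least cost of extending it in the replacement of $B^*$ in $H$, are within a factor $1+\varepsilon_0$ of each other.

*Proof.* Call the two costs $F^*$ and $\hat F$, and let $\sigma$ be the coloring of the hubs. Then $\hat F$ equals $F_B(\sigma)$ plus the number of private vertices whose color differs from that of the first hub.

*Case 1: $\sigma$ is constant, say 0.* Then $\hat F$ counts the private vertices of color 1. Coloring the whole core 0 shows that $F^*\le\hat F$.

For the other direction, let $Y$ be the set of core vertices of color 1 in an optimal extension. Let $z$ be the number of inner edges leaving $Y$ plus the number of attached ports in $Y$. All these edges are cut in $B^*$.

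Every original port or boundary edge of $Y$ is either counted by $z$ or has left a scar. So (1) gives $\mu(Y)\le7(z+\operatorname{sc}(Y))$. Summing (2) over $Y$ yields
$$\operatorname{sc}(Y)\le(1+\xi)z+7\xi\big(z+\operatorname{sc}(Y)\big).$$
Since $\xi\le\varepsilon_0/30$, it follows that $\operatorname{sc}(Y)\le(1+\varepsilon_0)z$.

A private vertex of color 1 either has its neighbor in $Y$, where it has a scar, or contributes a further cut edge. Hence $\hat F\le(1+\varepsilon_0)F^*$.

*Case 2: $\sigma$ is not constant.* Let $\Delta$ be the damage. There are at most $\Delta$ private vertices, so $F_B(\sigma)\le\hat F\le F_B(\sigma)+\Delta$. Restricting an optimal coloring of $B^\circ$ to the core shows that $F^*\le F_B(\sigma)+\Delta$.

Conversely, extend an optimal coloring of $B^*$ to $B^\circ$ by giving every removed vertex color 0. Any additional cut edge either left a scar or is the edge of a port at a removed vertex. Thus $F^*\ge F_B(\sigma)-\Delta$.

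By (3) and Definition 1.6, $\Delta\le\varepsilon_0F_B(\sigma)/4$. Both costs therefore lie within a factor $1\pm\varepsilon_0/4$ of $F_B(\sigma)$. ∎

**Lemma 2.3 (Lower bound).** Property (S3) holds.

*Proof.* By Lemma 2.2, a coloring of $H$ gives a coloring of $G^*$ whose cost is at most $1+\varepsilon_0$ times as large, and which agrees with it on the free vertices. Restrict this coloring to $V(G)$. The cost does not increase, because a cut outer edge corresponds to a path that contains a cut edge. ∎

**Lemma 2.4 (Upper bound).** Property (S4) holds.

*Proof.* Fix a minimum $(a,b)$-cut $X$ of the final graph $G$, and let its cost be $\lambda$. Give color 0 to vertices that are no longer present. Neither $X$ nor the batches depend on the algorithm's random choices. We may therefore apply Theorem 1.8 to each call of Create, conditioned on the earlier calls.

There are at most $Z$ calls. The expected sum computed in item 1 is thus at most $Z\varepsilon_0x$. By Markov's inequality, the probability of any abort is at most $LZ\varepsilon_0$.

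Extend $X$ to $G^*$ as follows. Each private vertex takes the color of its core neighbor. Each hub takes the majority color of its original group. Call an attached port *wrong* if its color differs from that of its hub. The extended coloring costs at most $\lambda$ plus twice the number of wrong ports.

Over at most $L$ batches, an attached port has lost fewer than $d/6$ of its paths. By Theorem 1.8(b), with high probability every wrong port still has at least $d/6$ intact paths ending in the other color. Each such path contains a current edge cut by $X$.

The number of wrong ports is consequently at most 6 times the total load on the edges cut by $X$. Its expectation is at most $6Z\varepsilon_0\lambda$. Except with probability $12Z\sqrt{\varepsilon_0}+o(1)$, the extended coloring costs at most $(1+\sqrt{\varepsilon_0})\lambda$. Lemma 2.2 then gives
$$\lambda_H(a,b)\le(1+\varepsilon_0)(1+\sqrt{\varepsilon_0})\lambda.$$
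A sufficiently small $\varepsilon_0$ proves (S4). ∎

### 2.2 Running Time

**Lemma 2.5.** There are at most $Z$ steps, and (S1) and (S2) hold.

*Proof.* Item 1 inspects at most $dx$ paths, detaches at most $6Lx$ ports, and creates $O(x)$ scars.

Suppose that item 2 starts with $y$ unprocessed scars in total. A dissolved block with $y_B$ of these scars has $b<y_B/(c\eta)$. By (1) and (3), its total $\mu$ and its number of scars are $O(y_B/\eta)$. Lemma 2.1 gives the same bounds for the sets removed from other blocks.

Every outer edge at a released vertex is accounted for by an original port or a scar. The number of former inner edges in $G[U]$ is at most $q\mu(U)$. Hence Create runs with $N=O(y\log m)$. The step takes $y\,q^{O(1)}$ time and changes $O(ym^{3/K}\log m)$ edges of $H$, including the gadgets that are removed and added.

At most $N/q$ ports are unrouted. The next step therefore has parameter $O((N/q)\log m)\le N/p$. Initially $N=O(m)=O(p^L)$, and no port is unrouted once $N<q$. So the preprocessing and each batch take at most $L+1$ steps, and their costs are dominated by the first step.

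For preprocessing, the first step has $N=O(|E(G)|/q+1)$. Finally, $O(m^{3/K}\log m)\le\Gamma$ for large $m$, since $\Gamma=m^{4/K}$. ∎

This completes the proof of Theorem 1.9.

## 3 Constructing Random Portals

We now derive Theorem 1.8 from Theorem 1.7. We use the constant-approximate distance oracle of Haeupler, Long and Saranurak, with its parameter set so that the overhead is $O(p)$.

**Theorem 3.1 ([HLS24]).** There are a constant $\nu=\nu(L)$ and a deterministic data structure for undirected graphs on $O(m)$ vertices with polynomially bounded positive integer lengths, with the following guarantees. It is initialized in $O(p)$ time per vertex and edge, and it processes an edge insertion or deletion in $O(p)$ time. Given $u,v$, it returns an estimate in $[\operatorname{dist}(u,v),\,\nu\operatorname{dist}(u,v)]$ in $O(p)$ time. On request, it reports a $u$–$v$ walk of length at most $\nu\operatorname{dist}(u,v)$, in $O(p)$ time per edge of the walk.

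### 3.1 The Multiplicative Weights Algorithm

If $P$ has no edges, make each vertex a block with one group and use empty paths. Otherwise, set
$$M=q^4,\qquad \varepsilon_2=\frac{\varepsilon_0}{12},\qquad \varepsilon_1=\frac{\varepsilon_2}{16\nu^34^L},\qquad \beta=\frac{\ln m}{d\varepsilon_2M}.$$
Give each edge weight $w_e=1$, and run $M$ phases. Each phase proceeds as follows.

1. Let $W=\sum_ew_e$ at the start of the phase. Throughout the phase, $\ell_e$ is the least power of two that is at least $\max\{w_e,W/|E(P)|\}$. At the start, $\|\ell\|\le4W$. Apply Theorem 1.7 and initialize the oracle.
2. For each group, draw $d$ independent uniform permutations of its ports. Pair each port with its $d$ images. For each pair, let $D$ be the oracle's initial estimate of its distance, rounded up to a power of two. A pair whose ports lie at the same vertex gets the empty path.
3. Process the remaining pairs one at a time. If the current estimate exceeds $\nu4^LD$, *skip* the pair. Otherwise, obtain a walk and shorten it to a simple path. Multiply $w_e$ by $1+\beta$ along this path, and report any changed lengths to the oracle.
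4. A port is *unrouted* if any of its $d$ pairs was skipped. The phase is *good* if at most $N/q$ ports are unrouted.

The output is the decomposition and the paths of a uniformly random good phase. Note that lengths never decrease, either within a phase or between phases.

**Lemma 3.2.** The walks of one phase have total length at most $d\varepsilon_2W$. Over all phases, each edge lies on at most $6d\varepsilon_2M$ paths.

*Proof.* A walk has length at most $\nu^24^LD$. This is at most $2\nu^34^L$ times the distance of its pair at the start of the phase.

That distance is at most the sum of the two distances to the group's center. Each port occurs twice for each permutation. By Theorem 1.7, the initial distances therefore sum to at most $2d\varepsilon_1\|\ell\|\le8d\varepsilon_1W$. The first claim follows from the choice of $\varepsilon_1$.

Since $w_e\le\ell_e$, a phase multiplies the total weight by at most $1+\beta d\varepsilon_2$. The final total is thus at most $|E(P)|\cdot m\le m^3$. If $e$ lies on $j$ paths, then $(1+\beta)^j\le m^3$. Hence $j\le6(\ln m)/\beta=6d\varepsilon_2M$. ∎

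### 3.2 Bounding the Number of Bad Phases

Routing can stretch the very distances on which a decomposition was based. We show that this cannot happen often, because it makes balls shrink. The idea comes from length-constrained expander decompositions [HRG22].

**Lemma 3.3.** At least $M/2$ phases are good.

*Proof.* A *site* is an element of $T$ or an end of an edge of $P$. There are at most $3qN$ sites, and in each phase the ports are distinct sites.

Let $B(u,r)$ be the set of vertices within current distance $r$ of $u$. All finite distances are polynomially bounded. Let $r$ range over the $O(\log m)$ powers of two from 1 to a sufficiently large polynomial in $m$, and define
$$\Phi=\sum_{\text{sites }u}\ \sum_r\ \ln|B(u,r)|.$$
No term ever increases, and $0\le\Phi=O(qN\log^2m)$.

Consider a skipped pair $u,v$. Its distance was at most $D$ at the start of the phase and exceeds $4^LD$ at the end. Since $|V(P)|\le q^L$, there is an $i\in\{0,2,\dots,2L-2\}$ such that, at the start,
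$$|B(u,2^{i+2}D)|\le q\,|B(u,2^iD)|.$$

Put $r=2^{i+1}D$. At the start, both $B(u,r)$ and $B(v,r)$ contain $B(u,2^iD)$ and are contained in $B(u,2^{i+2}D)$. At the end they are disjoint, because $2r\le4^LD$. One of them has therefore lost at least a $1/(2q)$ fraction of its vertices. The corresponding term of $\Phi$ has dropped by at least $1/(2q)$.

A bad phase has more than $N/q$ skipped pairs, and each port belongs to at most $2d$ pairs. Thus $\Phi$ drops by at least $N/(4dq^2)$. There are $O(dq^3\log^2m)\le M/2$ bad phases. ∎

*Proof of Theorem 1.8.* By Lemmas 3.2 and 3.3, the average load of an edge over the good phases is at most $12\varepsilon_2=\varepsilon_0$. This proves (a).

For (b), condition on the groups of a phase. The $d$ partners of a port are independent uniform members of its group. Each has the majority color with probability at least $1/2$. A Chernoff bound, followed by a union bound over all ports and phases, proves (b).

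Every edge has length at least $W/|E(P)|$. By Lemma 3.2, the walks of one phase thus have $O(d|E(P)|)$ edges in total. Each length doubles $O(\log m)$ times. Every phase therefore takes $Nq^{O(1)}$ time, and there are $q^4$ phases. ∎

## 4 Portals for a Given Metric

This section proves Theorem 1.7. We may assume that $P$ has an edge. Logarithms are to base two, and until the parameters are fixed in Section 4.2, $O(\cdot)$ hides only absolute constants.

### 4.1 Choosing a Scale

Cohen's algorithm [Coh97] computes, in near-linear time and with high probability, estimates $\hat n(v,x)$ within a factor 2 of $|B(v,x)|$ for all $v$ and $x$. By taking running maxima, we make them nondecreasing in $x$.

Let $\varepsilon'$ be a small constant, and put $J=\lceil(\log m)/K\rceil$. Draw $j$ uniformly from $\{0,\dots,J-1\}$ and set
$$R=2^{-j}\,\varepsilon'\|\ell\|/N.$$
For $x\le R$, call $v$ *$(x,g)$-tame* if $\hat n(v,8R)\le g\,\hat n(v,x)$.

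**Lemma 4.1.**

- **(a)** Let $\rho\ge2$ be a power of two. A fixed vertex fails to be $(R/\rho,g)$-tame with probability $O(K\log\rho/\log g)$.
- **(b)** Consider a set of $(x,g)$-tame vertices whose pairwise distances exceed $2x$. At most $4g$ of them lie within distance $3R$ of any one vertex.

*Proof.* For (a), sum $\log\big(\hat n(v,8R)/\hat n(v,R/\rho)\big)$ over the $J$ possible values of $R$. This sum splits into $\log(8\rho)$ telescoping sums, each $O(\log m)$. The terms are nonnegative, so Markov's inequality applies.

For (b), among the vertices in question choose $v$ with $|B(v,x)|$ smallest. Their balls of radius $x$ are disjoint and lie inside $B(v,7R)$. Tameness gives $|B(v,7R)|\le4g\,|B(v,x)|$. ∎

We use three further constants, $g_1$, $\rho$ and $g_2$. Call a vertex *regular* if it is $(R/2,g_1)$-tame. Call it *fat* if it is $(R/\rho,g_2)$-tame.

### 4.2 The Two Partitions

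**The First Partition.** Choose a maximal set $\mathcal C$ of regular vertices with pairwise distances greater than $R$. Give each $c\in\mathcal C$ a ball of uniformly random radius in $[R,2R]$. In a fixed order, each ball takes its unassigned vertices as a block. Every regular vertex is assigned in this way.

By Lemma 4.1(b), at most $8g_1$ of these balls can reach an end of a given edge $e$. Given $R$, the probability that some ball contains exactly one end of $e$ is at most
$$8g_1\ell_e/R.\tag{4}$$

Also choose a maximal set $\mathcal N$ of fat vertices with pairwise distances greater than $2R/\rho$. In the block of $c$, a port at a fat vertex takes its nearest point of $\mathcal N$ as its center. Every other port takes $c$ as its center. Ports of the block with the same center form a group.

All these centers lie within $3R$ of $c$. By Lemma 4.1(b), the block has at most $k=4g_2+1$ groups. A fat port moves at most $2R/\rho$, and any other port moves at most $2R$.

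Both maximal sets, and the balls around their points, can be found greedily with truncated runs of Dijkstra's algorithm. Lemma 4.1(b) bounds the number of runs that reach any vertex.

**The Second Partition.** The unassigned vertices are handled by a variant of the random partition of [CKR04] in which the radii decrease.

Draw independent uniform vertices $c_1,c_2,\dots$, a total of $O(|V(P)|\log m)\le m^2$ of them. With high probability every vertex is drawn. Draw $\zeta$ uniformly from $[1,2]$, and put
$$r_i=\frac{R}{2\rho}\,i^{-1/K}.$$
Assign each vertex to the first $c_i$ within distance $\zeta r_i$ of it. Among the vertices left over from the first partition, those assigned to the same $c_i$ form a block. This block has one group, with center $c_i$.

Since the radii decrease, the center chosen by a vertex is closer to it than all earlier centers. The assignment can therefore be read from the least-element lists of [Coh97] in near-linear time.

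Say that an edge is *split at $i$* if the ball of $c_i$ is the first to contain either end of the edge, and it contains only one end.

**Lemma 4.2.** Given $R$, every edge $e$ satisfies $\sum_ir_i\Pr[e\text{ is split at }i]\le2^{K+1}\ell_e$.

*Proof.* For a vertex $c$, let $D(c)$ be its distance to the nearer end of $e$. Let $\pi_j=\Pr[D(c)\le r_j]$ for a uniform vertex $c$.

If $e$ is split at $i$, then $D(c_j)>r_j$ for all $j<i$, and $D(c_i)\le\zeta r_i<D(c_i)+\ell_e$. By independence,
$$r_i\Pr[e\text{ is split at }i]\le\ell_e\,\Pr[D(c)\le2r_i]\prod_{j<i}(1-\pi_j).$$

The indices $i<2^K$ contribute at most $2^K\ell_e$. For larger $i$, put $t=\lfloor i/2^K\rfloor$. Then $2r_i\le r_t$, so the right side is at most $\ell_e\,\pi_t\prod_{j<t}(1-\pi_j)$. Each $t$ arises from $2^K$ indices, and $\sum_t\pi_t\prod_{j<t}(1-\pi_j)\le1$. ∎

**The Total Distance.** There are three kinds of ports.

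- Each element of $T$ moves at most $2R$. Together they contribute at most $2\varepsilon'\|\ell\|$.
- Consider an edge whose ends are separated by a ball of the first partition. Each end moves at most $2R/\rho$, unless it is not fat, in which case it moves at most $2R$. By (4) and Lemma 4.1(a), the edge contributes $O(g_1/\rho+g_1K\log\rho/\log g_2)\,\ell_e$ in expectation.
- Every other edge between blocks has two irregular ends and is split at some $i$. Each end then moves at most $2r_i$. Regularity depends only on $R$. By Lemmas 4.1(a) and 4.2, the edge contributes $O(2^KK/\log g_1)\,\ell_e$ in expectation.

Choose $g_1$, then $\rho$, and then $g_2$ large enough that each coefficient is at most $\varepsilon'$. The expected total distance is then $O(\varepsilon')\|\ell\|$, with an absolute constant.

**The Number of Ports.** Let $b_1$ be the number of ports in blocks of the first partition. By (4), $\mathbb E[b_1R]=O(g_1)\|\ell\|$.

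We always have $R\ge\varepsilon'\|\ell\|/(Nm^{1/K})$ and $r_i\ge R/(2\rho m^{2/K})$. So (4) and Lemma 4.2 bound the expected total number of ports by a constant times $Nm^{3/K}$.

With probability at least $1/4$, the total distance, the product $b_1R$, and the number of ports are all at most four times these bounds. We repeat the construction until this happens.

### 4.3 Making the Hubs Well Connected

It remains to ensure that $F_B(\sigma)\ge\theta b$ for nonconstant $\sigma$. This is vacuous for blocks with one group, which include all blocks of the second partition.

Suppose that a block has a nonconstant $\sigma$ with $F_B(\sigma)<\theta b$. We can test this with $2^k$ max-flow calls. Split the block and its hubs according to an optimal coloring. This creates two ports for each cut edge of $P[B]$, and it separates some existing ports from their hubs. Fewer than $2\theta b$ ports are affected in total. Assign each of them to any hub on its own side, and discard empty groups and blocks.

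Each side has fewer hubs than the block that was split. An original block with $b_0$ ports therefore undergoes fewer than $k$ splits in all. If $\theta\le1/(4k)$, its parts together always have at most $(1+2\theta)^kb_0\le2b_0$ ports.

An affected port and its new center are within $2R$ and $3R$, respectively, of the same point of $\mathcal C$. The splits thus add at most $20k\theta\,b_0R$ to the total distance. Summed over all blocks, this is $O(k\theta g_1)\|\ell\|$, which is at most $\varepsilon'\|\ell\|$ for a small enough constant $\theta$.

Taking $\varepsilon'$ to be a sufficiently small multiple of $\varepsilon_1$ proves Theorem 1.7. ∎

## 5 Conclusion

We have shown that a $(1+\varepsilon)$-approximation of an undirected max-flow value can be maintained under both insertions and deletions in subpolynomial time. The reason is structural: after a random perturbation that barely changes any given cut, a graph splits into large regions that interact through a constant number of vertices each.

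Several questions remain open. Can the factor $\lambda(s,t)$ be removed from the query time, giving a dynamic counterpart of the Gomory-Hu tree? Can one handle an adaptive adversary, or change a large capacity in a single update? And can the dependence on $1/\varepsilon$ be made polynomial?

## A Reduction to a Few Batches

We prove Lemma 1.5. Assume that $\varepsilon\le1$, and use batch sparsifiers with accuracy $\alpha=\varepsilon/(4L)$. Put $m_i=p^{L-i}$.

**The Hierarchy.** Let $G_0=G$. Level $j$ is a batch sparsifier with input $G_j$ and output $G_{j+1}$. A batch given to level 0 produces a batch for level 1, and so on. Every preprocessing run and every batch uses fresh random bits.

We keep nested states $\Sigma_0,\dots,\Sigma_{L-3}$. The state $\Sigma_i$ contains levels $0,\dots,i$. It describes the graph as it was when the number of updates was last divisible by $m_{i+2}$.

- To compute $\Sigma_0$, preprocess the current graph.
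- To compute $\Sigma_i$ for $i\ge1$, first return to $\Sigma_{i-1}$ by undoing logged memory changes. Pass all updates made since then, fewer than $m_{i+1}$ of them, through levels $0,\dots,i-1$ as one batch. Then preprocess $G_i$ to create level $i$.

If a level aborts, the state being computed and all deeper states are unavailable until they are next recomputed.

**Queries with a Threshold.** Given $s,t$ and an integer $\tau\ge1$, we estimate $\min\{\lambda(s,t),\tau\}$. If $2\tau>m_2$, we run a static max-flow on $G$, which has at most $2\tau q$ edges.

Otherwise, take the largest $i$ with $m_{i+2}\ge2\tau$ and return temporarily to $\Sigma_i$. Form one batch from the updates made since then, together with $\tau$ edges from a new vertex $s^*$ to $s$ and $\tau$ edges from a new vertex $t^*$ to $t$. After this batch,
$$\lambda_{G_0}(s^*,t^*)=\min\{\lambda(s,t),\tau\}.$$
Pass the batch through levels $0,\dots,i$, and compute $\lambda(s^*,t^*)$ in $G_{i+1}$. Finally, undo the batch and replay the logs of the deeper states.

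**Running Time.** Not counting batches that have been undone, level $j$ receives at most $L$ batches. Each of them originates from at most $2m_{j+2}$ updates to $G$. By (S1), (S2) and induction on $j$,
$$|E(G_{j+1})|\le2\Gamma m_{j+2}+2L\Gamma^{j+1}m_{j+2}\le m_{j+1},$$
because $\Gamma^L=\sqrt p$.

Computing $\Sigma_i$ therefore takes $m_i\,q^{O(1)}$ time, and it happens once every $m_{i+2}=m_i/q$ updates. The amortized update time is $q^{O(1)}$. A threshold query takes $\tau\,q^{O(1)}$ time, since $m_{i+1}<2\tau q$. This includes undoing and replaying the deeper states.

**Correctness.** Fix a query. The input of level $j$ is determined by the update sequence and the random bits of levels $0,\dots,j-1$. Conditioned on those bits, it is fixed in advance, so (S4) applies.

With probability at least $1-L\alpha\ge3/4$, no level aborts and the answer is at most $(1+\alpha)^L\le1+\varepsilon$ times the true value. By (S3), every answer produced is at least the true value divided by $1+\varepsilon$.

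Run $O(\log m)$ independent copies and take the smallest available answer. It is correct with high probability. Queries leave the states unchanged, so a union bound over all pairs and thresholds also covers queries chosen adaptively.

To approximate $\lambda(s,t)$ itself, try $\tau=1,2,4,\dots$, and stop at the first answer smaller than $\tau/2$. At that point $\lambda(s,t)<\tau$, so the answer approximates $\lambda(s,t)$. The search ends with $\tau=O(\lambda(s,t)+1)$, and its total time is $(\lambda(s,t)+1)\,q^{O(1)}$. ∎
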